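\documentclass[11pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\gen}[1]{\langle#1\rangle}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Lin}{\mathrm{Lin}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

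\title{Orders of eigenvalues and conductors of characters in a finite group\footnote{2020 Mathematics Subject Classification 20C15, 20C33.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $G$ be a finite group and $\chi\in\Irr(G)$. The \emph{conductor} $c(\chi)$ is the least $n$ such that the field of values $\Q(\chi)$ lies in the cyclotomic field $\Q_n$. By an \emph{eigenvalue of $\chi$} we mean an eigenvalue of one of the matrices in a representation affording $\chi$. As the values of $\chi$ are sums of eigenvalues, every prime power dividing $c(\chi)$ is the order of an eigenvalue. Boltje, Kleshchev, Navarro and Tiep conjectured that this is also true of $c(\chi)$ itself (see \cite{BKNT} and \cite[Conjecture A]{BN}). We prove their conjecture:

\begin{thm}\label{main}
Let $G$ be a finite group and let $\chi\in\Irr(G)$. Then $\chi$ has an eigenvalue of order $c(\chi)$. Equivalently, the restriction of $\chi$ to some subgroup has a linear constituent of order $c(\chi)$.
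\end{thm}

We recall what was known. The conjecture was proved for solvable groups in \cite{BKNT} and checked by computer for the sporadic groups. Boltje and Navarro \cite{BN} showed that it is equivalent to the positivity of an integer defined by Adams operations. They note that it had not been reduced to simple groups, and the survey \cite{Hung} lists it as open even for simple groups.

The conjecture is a strong form of Feit's conjecture \cite{Feit} that $G$ has an element of order $c(\chi)$. For the latter see \cite{Brauer}, the solvable case in \cite{AC,FT}, and the reduction theorem in \cite{BKNT}, which we do not use. It also implies the inequality $\abs{\Q_{c(\chi)}:\Q(\chi)}\leq\chi(1)$ proposed in \cite{HT}. Finding an eigenvalue is harder than finding an element, because a character correspondence that respects fields of values need not respect eigenvalues. For example, the cuspidal character of $SL_2(2^f)$ attached to a character $\vartheta$ of the nonsplit torus contains every character of that torus \emph{except} $\vartheta^{\pm1}$.

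Our starting point is the method of Wilde \cite{Wilde}. There, $[\chi,\chi]=1$ shows that a class function built from $\chi$ is not integral at some prime. Brauer's theorem moves this failure to a subgroup, where it is set against the divisibility of a Galois trace. We apply the same steps to a weighted sum of the Galois conjugates of $\chi$. This deals at one stroke with all primes whose ramification index in $\Q(\chi)$ is even. The remaining primes are treated using the classification of finite simple groups.

In Section \ref{Arbitrary} we carry out this first step, for arbitrary $G$. In Section \ref{Primitive} we trace the remaining obstruction to a nonabelian chief factor of a minimal counterexample. Section \ref{Lie} sets up Deligne--Lusztig varieties with an action of automorphisms, and in Section \ref{Descent} we use Smith theory on these varieties to transfer eigenvalues from a Levi subgroup. Section \ref{Simple} completes the proof.

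\section{Results for arbitrary $G$}\label{Arbitrary}

Write $\Gal(\Q^{ab}/\Q)=\prod_pI_p$, where $I_p\cong\Z_p^\times$ fixes the roots of unity of order prime to $p$. Let $\chi\in\Irr(G)$ and $A=\Gal(\Q(\chi)/\Q)$. For a prime power $p^a>1$, let $A(p^a)$ be the image in $A$ of the subgroup of $I_p$ fixing the $p^{a-1}$-th roots of unity. Thus $p^a$ divides $c(\chi)$ if and only if $A(p^a)\neq1$.

\begin{thm}\label{congruence}
Let $m$ be a positive integer, $\ell$ a prime and $\psi$ a linear character of $A$. Suppose that for each prime $p$ dividing $m$, either $\ell$ divides $\abs{A(m_p)}$ or $\psi$ is nontrivial on $A(m_p)$. Then $\chi$ has an eigenvalue of order $m$.
\end{thm}

\begin{proof}
Put $\Theta=\sum_{a\in A}\overline{\psi(a)}\chi^a$, so that $[\Theta,\chi]=1$. Let $\mathfrak{l}$ be a maximal ideal of the ring of algebraic integers containing $\ell$. By Brauer's induction theorem, there is a linear character $\lambda$ of a subgroup $H$ with $[\Theta_H,\lambda]\notin\mathfrak{l}$.

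Suppose $m_p\nmid o(\lambda)$ for some $p$. Then the automorphisms defining $A(m_p)$ fix $\lambda$, so $[\chi^a_H,\lambda]$ depends only on the coset $aA(m_p)$. Hence $[\Theta_H,\lambda]$ is an algebraic integer multiple of $\sum_{a\in A(m_p)}\overline{\psi(a)}$. By hypothesis this sum is zero or divisible by $\ell$, a contradiction. So $m$ divides $o(\lambda)$. As $\lambda$ is a constituent of some $\chi^a_H$, a Galois conjugate of $\lambda$ is a constituent of $\chi_H$, and it takes a value of order $m$.
\end{proof}

\begin{cor}
Theorem \ref{main} holds for $\chi$ if $A$ has at most one noncyclic Sylow subgroup.
\end{cor}

\begin{proof}
Choose $\ell$ so that the $\ell$-complement of $A$ is cyclic, and $\psi$ faithful on this complement.
\end{proof}

It is convenient to say that a prime $p\geq19$ is \emph{linked} for $\chi$ if the following two conditions hold.
\begin{itemize}
\item[(a)] The image of $I_p$ in $A$ is nontrivial, of odd order dividing $p-1$.
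\item[(b)] For no odd prime $\ell$ does $A$ have a linear character of $\ell$-power order which is nontrivial on $I_p$ and trivial on $I_{p'}$ for all primes $p'\neq p,\ell$.
\end{itemize}

\begin{thm}\label{unlinked}
If no prime is linked for $\chi$, then $\chi$ has an eigenvalue of order $c(\chi)$.
\end{thm}

\begin{proof}
Let $n=c(\chi)$, and consider the primes $p\mid n$ with $\abs{A(n_p)}$ odd. By Theorem \ref{congruence} for the prime $2$, it suffices to find a linear character of $A$ which is nontrivial on each of these groups $A(n_p)$. For each such $p$ we choose an odd prime $\ell(p)$ and an $\ell(p)$-element $1\neq a_p\in A(n_p)$, as follows.

If $p^2\mid n$ then $\abs{A(n_p)}=p$, and we take $\ell(p)=p$. Otherwise $p-1$ has an odd prime factor, so $p\in\{7,11,13\}$ or $p\geq19$. We take $\ell(7)=\ell(13)=3$ and $\ell(11)=5$. If $p\geq19$ then (b) fails. This provides $\ell(p)$ and a character $\psi_p$, and we choose $a_p$ with $\psi_p(a_p)\neq1$.

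Fix an odd prime $\ell$. We find a character $\psi$ of $\ell$-power order with $\psi(a_p)\neq1$ whenever $\ell(p)=\ell$; the product of these over all $\ell$ is the character we want. At most three of the primes $p$ with $\ell(p)=\ell$ come without a character $\psi_p$. An abelian $\ell$-group is not the union of three proper subgroups, so we can first satisfy the conditions at these primes.

Take the other primes $p$ in turn, and replace $\psi$ by $\psi\psi_p^e$ with $e\in\{0,1,2\}$. At most one value of $e$ violates the condition at $p$, and at most one violates the condition at $\ell$, if there is one. The other conditions are unaffected. So a suitable $e$ exists at each step.
\end{proof}

\section{Primitive characters}\label{Primitive}

From now on, $(G,\chi)$ is a counterexample to Theorem \ref{main} with $\abs{G}$ minimal, and $n=c(\chi)$. If $\chi=\xi^G$, then $\Q(\chi)\subseteq\Q(\xi)$ and every eigenvalue of $\xi$ is an eigenvalue of $\chi$. So $\chi$ is primitive. In particular, its restriction to any normal subgroup is a multiple of a $G$-invariant irreducible character with values in $\Q(\chi)$.

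By Theorem \ref{unlinked} there is a linked prime $p$, which we fix. Fix also a prime $\ell$ dividing the order of the image of $I_p$ in $A$, and a generator $\sigma$ of the Sylow $\ell$-subgroup of $I_p$. Then $\ell$ is odd, $\ell\neq p$ and $\chi^\sigma\neq\chi$. On $p$-power roots of unity, $\sigma$ is the $k$-th power map for some $k\in\Z_p^\times$ of $\ell$-power order. We record three consequences of (a) and (b).
\begin{itemize}
\item[(L1)] The involution of $I_p$ fixes $\chi$.
\item[(L2)] $\Q(\chi)\cap\Q_{p^a}=\Q$ for all $a$.
\item[(L3)] There is an $\ell$-element $\tau\in\prod_{p'\neq p,\ell}I_{p'}$ such that $\sigma\tau$ fixes $\chi$.
\end{itemize}
Indeed, the field in (L2) has odd degree, so it is $\Q$ by (b). Also (b) shows that the image of $\sigma$ in $A$ lies in the subgroup generated by the $I_{p'}$ with $p'\neq p,\ell$. All three statements pass to any character with values in $\Q(\chi)$.

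Let $K/N$ be a nonabelian chief factor of $G$, and let $\kappa\in\Irr(K)$ and $\varphi\in\Irr(N)$ lie under $\chi$. The universal cover of $K/N$ is a direct power $X^c$ of a quasisimple group $X$. Let $\hat K$ be the fibre product of $K$ and $X^c$ over $K/N$. Then $G$ acts on $\hat K$, and $\hat K/N\cong X^c$ is perfect with trivial multiplier. So $\varphi$ has a unique extension $\hat\varphi$ to $\hat K$. By Gallagher's theorem, $\kappa$ is the product of $\hat\varphi$ with a unique irreducible character of $X^c$.

By uniqueness, both factors are $G$-invariant and have values in $\Q(\kappa)$, and $\Q(\hat\varphi)=\Q(\varphi)$. We may therefore identify the copies of $X$ so that the second factor is $\theta\times\dots\times\theta$ with $\theta\in\Irr(X)$. Then $G$ acts on $X^c$ through $\Aut(X)_\theta\wr S_c$. We call $(X,\theta)$ a \emph{quasisimple factor} of $\chi$. Note that $\Q(\theta)\subseteq\Q(\chi)$.

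We say that $\theta$ is \emph{inert} if, for every $\ell$-element $\alpha\in\Aut(X)_\theta$, the extensions of $\theta$ to $X\rtimes\gen{\alpha}$ are fixed by $\sigma$. It is enough to check one extension, since $\sigma$ fixes linear characters of $\ell$-power order.

\begin{thm}\label{notinert}
Some quasisimple factor of $\chi$ is not inert.
\end{thm}

\begin{proof}
Suppose all are inert. We prove the following for each term $N$ of a chief series of $G$, where $\varphi\in\Irr(N)$ lies under $\chi$:
\begin{itemize}
\item[$(*)$] For each $\ell$-element $g\in G$, the extensions of $\varphi$ to $N\gen{g}$ are fixed by $\sigma$.
\end{itemize}
For $N=G$ this contradicts $\chi^\sigma\neq\chi$. It is clear for $N=1$, so assume it for $N$. Let $K$ be the next term, let $\kappa\in\Irr(K)$ lie under $\chi$, and let $\kappa'$ extend $\kappa$ to $K\gen{g}$.

Suppose $K/N$ is a $p'$-group. Let $y\in K\gen{g}$ and let $\varphi'$ extend $\varphi$ to $N\gen{y}$. Then $\varphi'^\sigma=\varphi'\nu$ for a linear character $\nu$ of $N\gen{y}/N$. As $\sigma$ fixes $\nu$ and has $\ell$-power order, $\nu$ has $\ell$-power order. So $\nu=1$ by $(*)$ applied to $y_\ell$. The restriction of $\kappa'$ to $N\gen{y}$ is a sum of such characters $\varphi'$, so $\sigma$ fixes $\kappa'(y)$.

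Suppose $K/N$ is a $p$-group. By \cite[Theorem 6.18]{Isaacs}, either $\kappa$ extends $\varphi$ or it is fully ramified over $N$. In the second case take $a\in K\setminus N$. The $p$ extensions of $\varphi$ to $N\gen{a}$ are conjugate in $K$, so some $b\in K$ multiplies each of them by the same linear character $\nu$ of order $p$. Since $\sigma$ permutes these extensions and commutes with $b$, it fixes $\nu$, which is absurd.

So $\kappa$ extends $\varphi$, and $\kappa^\sigma=\kappa\nu$ for a unique $\nu\in\Irr(K/N)$. Any Galois automorphism fixing $\kappa$ fixes $\nu$, so $\nu=1$ by (L2). Now $\kappa'^\sigma=\kappa'\nu'$ with $\nu'\in\Irr(K\gen{g}/K)$, and restricting to $N\gen{g}$ shows that $\nu'=1$.

Finally suppose $K/N$ is nonabelian, and inflate $\kappa'$ to $\hat K\rtimes\gen{g}$. It is the product of an extension $\varphi'$ of $\hat\varphi$ and an extension $\theta'$ of $\theta\times\dots\times\theta$ to $X^c\rtimes\gen{g}$. We have $\varphi'^\sigma=\varphi'\nu$, where $\nu$ is trivial on $\hat K$, and $\nu(g)=1$ by $(*)$. As $\theta$ is inert, tensor induction along the orbits of $\gen{g}$ on the $c$ factors gives a $\sigma$-fixed extension of $\theta\times\dots\times\theta$. So $\theta'$ is also fixed, and the induction is complete.
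\end{proof}

The rest of the paper shows that every quasisimple factor is inert.

\section{Groups of Lie type}\label{Lie}

Let $\bG$ be a simple, simply connected algebraic group in characteristic $r$, with a Steinberg endomorphism $F$ such that $X=\bG^F$ is quasisimple. We refer to \cite{CE,DM,GM} for Deligne--Lusztig theory.

The bijective endomorphisms of $\bG$ generate a group of abstract automorphisms. It is the semidirect product of the algebraic automorphism group, which is $\bG_\ad$ extended by the graph automorphisms, with an infinite cyclic group. The projection to the latter is the \emph{degree}. Let $\cC$ be the centralizer of $F$ in this group. Then $\Aut(X)=\cC/\gen{F}$ by \cite[Section 2.5]{GLS}. For $\cN\subseteq\cC$ we write $\cN_0$ for the subgroup of elements of degree zero.

Let $\bM$ be an $F$-stable Levi subgroup and $M=\bM^F$. Let $\cN\subseteq\cC$ be a subgroup which normalizes $\bM$ and contains $F$ and the conjugations by elements of $M$. Suppose that $\cN_0$ normalizes a parabolic subgroup $\mathbf{U}\rtimes\bM$. Put $B=\cN/\gen{F}$, and let $F_0\in\cN$ have least positive degree. The following construction is a form of Digne's restriction of scalars \cite{Digne}, which was applied to the Jordan decomposition by Ruhstorfer \cite{Ruhstorfer}. Set
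$$\underline{\bG}=\{u:B\to\bG\ ;\ u(\alpha b)=\alpha(u(b))\text{ for }\alpha\in\cN_0\},\qquad(\underline{F}u)(b)=F_0(u(F_0^{-1}b)).$$
Then $\underline{\bG}$ is a product of copies of $\bG$, permuted cyclically by the Steinberg endomorphism $\underline{F}$. Evaluation at $1$ identifies $\underline{\bG}^{\underline{F}}$ with $X$, preserving Deligne--Lusztig characters and Lusztig series. Right translation is an algebraic action of $B$ on $\underline{\bG}$, which commutes with $\underline{F}$ and induces the given action on $X$. It preserves the subgroups $\underline{\bM}$ and $\underline{\mathbf{U}}$ of functions with values in $\bM$ and $\mathbf{U}$.

Therefore $(X\times M)\rtimes B$ acts on the Deligne--Lusztig variety
$$Y=\{u\in\underline{\bG}\ ;\ u^{-1}\underline{F}(u)\in\underline{\mathbf{U}}\}$$
by $(x,m,b):u\mapsto x\,b(u)\,m^{-1}$. For $m\in M$, the element $(m,m,1)$ acts in the same way as the element of $B$ defined by $m$. Let $R$ be the Lusztig induction from $M$ to $X$ given by $Y$; it commutes with $B$. We use the following facts, in which $v\neq r$ is a prime and $\cO$ is a large enough finite extension of $\Z_v$.
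\begin{itemize}
\item[(D1)] Lefschetz numbers of automorphisms of finite order are rational integers, independent of $v$. That of $g$ on $Y$ equals that of $g$ on the fixed points of $g_v$. If a finite group acts freely on a variety, then $R\Gamma_c(-,\cO)$ is a perfect complex for it. See \cite[Section 3]{DL}.
\item[(D2)] If $\theta\times\bar\mu\in\Irr(X\times M)$ occurs in some $H^i_c(Y)$, then the semisimple labels of $\theta$ and $\mu$ are geometrically conjugate. This follows from \cite[Theorem 6.2]{DL} by transitivity.
\item[(D3)] If $C_{\bG^*}(s)\subseteq\bM^*$, then $\pm R$ is a bijection from the series $\mathcal{E}(M,s)$ to $\mathcal{E}(X,s)$ \cite[Theorem 13.25]{DM}.
\item[(D4)] Let $s$ be a semisimple $v'$-element with $C^\circ_{\bG^*}(s)\subseteq\bM^*$, and let $e_s$ be the corresponding central idempotent of $\cO M$. Then $R\Gamma_c(Y,\cO)e_s$ has cohomology in a single degree, and this is a projective $\cO M$-module. See \cite[Section 11]{BR} and \cite[Section 7.A]{BDR}. (The variety used there is a quotient of ours by a connected unipotent group, which only shifts the degree.)
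\end{itemize}

The parabolic subgroup will come from the next lemma.

\begin{lem}\label{parabolic}
Let $\mathbf{Z}$ be a torus of $\bG$ or $\bG_\ad$, and let $z\in\mathbf{Z}$ be a $v$-element with $C_\bG(z)=C_\bG(\mathbf{Z})$. Suppose $\cN_0$ fixes $z$ and acts on $\mathbf{Z}$ through a $v'$-group. Then $\cN_0$ normalizes a parabolic subgroup with Levi complement $C_\bG(z)$.
\end{lem}

\begin{proof}
The norm map of this $v'$-group shows that $z$ lies in the torus $(\mathbf{Z}^{\cN_0})^\circ$. Take the parabolic subgroup defined by a generic cocharacter of that torus.
\end{proof}

\begin{thm}\label{easycases}
Let $\theta\in\mathcal{E}(X,s)$. Then $\theta$ is inert in each of the following cases:
\\$\mathrm{(i)}$ $p=r$;
\\$\mathrm{(ii)}$ $p\neq r$, $\bG$ is not of type $A$, and $s_p=1$.
\end{thm}

\begin{proof}
Let $\theta'$ extend $\theta$ to $X\rtimes\gen{\alpha}$, where $\alpha$ is an $\ell$-element. Consider an element $xy$ of this group, with $p$-part $x\in X$ and $p'$-part $y$. We must show that $\theta'(x^ky)=\theta'(xy)$.

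(i) Lift the automorphism induced by $y$ to $\hat y\in\cC$. The elements of degree zero in the abelian group $\gen{F,\hat y}$ form a cyclic $p'$-group. Its fixed point group $\mathbf{C}$ on $\bG$ is connected reductive \cite[Theorem 8.1]{Steinberg}. Also $C_X(y)=\mathbf{C}^{F_1}$, where $F_1\in\gen{F,\hat y}$ has least positive degree. By Tiep and Zalesskii \cite{TZ}, in good characteristic $p$ a unipotent element of a finite connected reductive group is conjugate to its $j^2$-th power for every $j$ prime to $p$. As $k$ is a square in $\Z_p^\times$, the elements $xy$ and $x^ky$ are conjugate.

(ii) Since $p\geq19$ is good and $\abs{Z(\bG)}\leq4$, the group $\bM=C_\bG(x)$ is a Levi subgroup and $x\in Z^\circ(\bM)$ \cite[Section 13.2]{CE}. Let $\cN$ be the stabilizer of $x$ in $\cC$. Then $\cN_0$ acts on $Z^\circ(\bM)$ through a group of order dividing $6$. So Lemma \ref{parabolic} applies and we may form $Y$.

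Inflate $\theta'$ to $X\rtimes\gen{y}$, and let it be afforded by $V$. Let $f$ be the virtual character of $M\rtimes\gen{y}$ afforded by $\sum_i(-1)^i\Hom_X(V,H^i_c(Y))$. If $\Lambda$ denotes the Lefschetz number, then
$$f(xy)=\frac{1}{\abs{X}}\sum_{h\in X}\overline{\theta'(hy)}\,\Lambda(h,x,y).$$
The $p$-part of $(h,x,y)$ acts by $u\mapsto x'ux^{-1}$, where $x'=(hy)_p\in X$. If it fixes $u\in Y$, then $u^{-1}\underline{F}(u)$ centralizes $x$. This element then lies in $\underline{\bM}\cap\underline{\mathbf{U}}=1$, so $u\in X$. By (D1), $\Lambda(h,x,y)$ is the number of $u\in X$ with $hy=u(xy)u^{-1}$. Hence $f(xy)=\overline{\theta'(xy)}$, and similarly $f(x^ky)=\overline{\theta'(x^ky)}$.

By (D2), the constituents of $f$ lie over characters of $M$ whose labels have order prime to $p$. The central $p$-element $x$ is in the kernel of these. So $f(xy)=f(y)=f(x^ky)$.
\end{proof}

\section{Descent to a Levi subgroup}\label{Descent}

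In this section $(X,\theta)$ is a quasisimple factor of $\chi$ with $X=\bG^F$, where $\bG$ has type $A$, or has type $B$, $C$ or $D$ and rank at least $5$. Let $\tilde\bG$ be the general linear group containing $\bG$ in type $A$, and let $\tilde\bG=\bG$ otherwise. Then $\cC$ acts on $\tilde\bG$, and Section \ref{Lie} applies to it as well. Put $\tilde X=\tilde\bG^F$ and $\Lin=\Irr(\tilde X/X)$, a cyclic group. Choose $\tilde\theta\in\mathcal{E}(\tilde X,s)$ over $\theta$, and let $m$ be the order of its stabilizer in $\Lin$.

Let $\pi$ be a set of odd primes and let $t$ be the $\pi$-part of $s^m$. Its centralizer $\bL^*$ in the dual of $\tilde\bG$ is a Levi subgroup, and in particular is connected. By duality we obtain a Levi subgroup $\tilde\bL$ of $\tilde\bG$ and a linear character $\lambda$ of $\tilde\bL^F$. Put $\bL=\tilde\bL\cap\bG$.

The class of $(\tilde\bL,\lambda)$ can be read off from $\tilde\theta$. If $\tilde\theta$ occurs in $R_\bT(\vartheta)$ then, up to conjugacy, $\bT\subseteq\tilde\bL$ and $\lambda$ extends $\vartheta_\pi^m$, and the coroots of $\tilde\bL$ are those annihilated by $\vartheta_\pi^m$. Replacing $\tilde\theta$ by $\tilde\theta\nu$, with $\nu\in\Lin$, replaces $\lambda$ by $\lambda\nu_\pi^m$.

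If $\phi\in\cC$ fixes $\theta$, then $\phi(\tilde\theta)=\tilde\theta\nu$ for some $\nu\in\Lin$, and $\nu^m$ is determined by $\phi$. Let $\cN$ be the group of those $\phi$ which also carry $(\tilde\bL,\lambda)$ to $(\tilde\bL,\lambda\nu_\pi^m)$. Then
\begin{equation}\label{frattini}
\Aut(X)_\theta=\Inn(X)\cdot\cN/\gen{F}\quad\text{and}\quad\cN\cap\bG_\ad\subseteq\bL_\ad,
\end{equation}
where $\bL_\ad$ is the image of $\bL$ in $\bG_\ad$. The first statement holds because $\tilde X=X\tilde\bL^F$. For the second, an element of $\cN\cap\bG_\ad$ fixes $\tilde\theta$ and so fixes $\lambda$, and the stabilizer of $t$ in the Weyl group is the Weyl group of $\bL^*$.

Let $F_0\in\cN$ have least positive degree and put $q_0=r^{\deg F_0}$; this number does not depend on $\pi$. Let $\bS$ be the identity component of the group of fixed points of $\cN_0$ on $Z(\bL_\ad)$. Its rational character group $V_\pi$ may be identified with the $\cN_0$-fixed part of the rational character group of $\bL$. On $V_\pi$ the map $F_0$ acts as $q_0w$, with $w$ of finite order. Put
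$$N_\pi=\abs{\bS^{F_0}}=\abs{\det(q_0w-1)}.$$

\begin{thm}\label{descent}
For every $\pi$, the map $w$ has no nonzero fixed vector in $V_\pi$, and every odd prime divisor of $N_\pi$ belongs to $\pi$.
\end{thm}

The idea of the proof is that otherwise a proper subgroup supplies an eigenvalue of order $n$, and that this eigenvalue survives in Tate cohomology. For Tate cohomology as a way of comparing the representations of a group and of a centralizer, see \cite{TV}.

\begin{proof}
Suppose the theorem is false.

\emph{Step 1: the Levi subgroup.} If $w$ has a nonzero fixed vector, then $\bS$ has an $F_0$-split cocharacter. It defines a proper $\cN$-stable parabolic subgroup with an $\cN$-stable Levi complement $\bM\supseteq\bL$. We call this the \emph{split case}, and we let $v$ be any prime not dividing $\abs{\tilde X}$.

Otherwise there is $z\in\bS^{F_0}$ of odd prime order $v\notin\pi$. It is fixed by $\cN$, and $\bM=C_\bG(z)$ is a proper Levi subgroup containing $\bL$.

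In either case, enlarge $\cN$ by the conjugations by elements of $M=\bM^F$. By \eqref{frattini} we then have $\cN\cap\bG_\ad\subseteq\bM_\ad$, so $\cN_0$ acts on the torus $Z(\bM_\ad)$ through a group of order at most $2$. Thus $\cN_0$ normalizes a parabolic subgroup with Levi complement $\bM$: the given one in the split case, and one from Lemma \ref{parabolic} otherwise. Form $B$, $Y$ and $R$, and likewise $\tilde M$ and $\tilde R$ for $\tilde\bG$. Then $\Aut(X)_\theta=\Inn(X)B$, and the inner automorphisms in $B$ are those induced by $M$. As $t$ is a power of $s_{v'}$, the centralizer of $s_{v'}$ lies in $\bL^*$, so (D3) and (D4) apply.

\emph{Step 2: there is a $B$-invariant $\mu\in\Irr(M)$ with $R\mu=\pm\theta$.} Consider the series $\mathcal{E}(\tilde M,s')$ with $s'\in\bL^*$ and $(s'^m)_\pi=t$. An element of the dual group conjugating one such $s'$ to another centralizes $t$. So by (D3), these series contain a unique $\tilde\mu$ with $\tilde R\tilde\mu=\pm\tilde\theta$, and it lies in $\mathcal{E}(\tilde M,s)$. If $\phi\in\cN$ and $\phi(\tilde\theta)=\tilde\theta\nu$, then uniqueness gives $\phi(\tilde\mu)=\tilde\mu\nu$. Taking $\phi=1$, we see that $\tilde\mu$ and $\tilde\theta$ have the same stabilizer in $\Lin$. Hence $\tilde\mu_M$ and $\tilde\theta_X$ are each the sum of $m$ distinct irreducible characters.

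Now $R(\tilde\mu_M)=\pm\tilde\theta_X$. By (D4), $\pm R$ takes the constituents of $\tilde\mu_M$ to genuine characters, and these are conjugate under $\tilde M$. So it takes them bijectively to the constituents of $\tilde\theta_X$. Let $\mu$ correspond to $\theta$. As $B$ permutes both sets of constituents, commutes with $R$ and fixes $\theta$, it fixes $\mu$.

\emph{Step 3: there is an eigenvalue of order $n$ in a proper subgroup.} Let $K/N$, $\hat K$ and $\hat\varphi$ be as in Section \ref{Primitive}. For the rest of the proof we write $X,M,Y,\theta,\mu$ for the $c$-th powers of these objects, and $z$ for $(z,\dots,z)$. Let $H$ be the preimage in $G$ of $B\wr S_c$. Then $G=KH$, and $K\cap H$ is the preimage of $M/Z(X)$. So $H$ is a proper subgroup, and $(X\times M)\rtimes H$ acts on $Y$.

For $x\in X$ put
$$\eta(x)=\frac{\varphi(1)}{\abs{N}}\sum_{(a,x)\in\hat K}\overline{\hat\varphi(a,x)}\,a\ \in\ \Q(\varphi)K.$$
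On the tensor product of modules affording $\hat\varphi$ and $\theta$, the orthogonality relations show that $\eta(x)$ acts as $1\otimes x$. (This is a standard device; compare \cite{Ladisch}.) So $\eta$ makes the module $V_\chi$ affording $\chi$ into a module for $X\rtimes H$, homogeneous over $\theta$. For $(a,x)\in\hat K$, the operator $x^{-1}a$ on $V_\chi$ is a $\Q(\varphi)$-linear combination of elements of $N$. Hence $V_\chi$ is irreducible for $X\rtimes H$, and $\Q(\chi)$ is contained in the field generated by $\Q(\varphi)$ and the traces of $X\rtimes H$ on $V_\chi$.

Let $U$ be the $\bar\mu$-isotypic part of $H^d_c(Y)$, where $d$ is the degree in (D4). It affords $\theta\times\bar\mu$ on $X\times M$. So $U\otimes_M-$ is an equivalence from $M\rtimes H$-modules homogeneous over $\mu$ to $X\rtimes H$-modules homogeneous over $\theta$. Write
$$V_\chi=U\otimes_MV',$$
with $V'$ irreducible, and let $\xi$ be the character of $H$ on $V'$.

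If $(a,x)\in\hat K$ and $x\in M$, then $a\in H$ acts on $Y$ as $(x,x)$ does. So the operators $x^{-1}a$ on $V'$ and on $V_\chi$ correspond under the equivalence. It follows that $\xi_N$ is a multiple of $\varphi$, and that each $x\in M$ acts on $V'$ as $\eta(x)\in\Q(\varphi)H$. Thus $\xi$ is irreducible, and the traces of $M\rtimes H$ on $V'$ lie in $\Q(\xi)$. The traces of $X\rtimes H$ on $V_\chi$ are rational combinations of these, by (D1). Therefore $\Q(\chi)\subseteq\Q(\xi)$. By the minimality of $G$, some $y\in H$ has an eigenvalue of order $n$ on $V'$.

\emph{Step 4: the eigenvalue passes to $\chi$.} In the split case, $Y$ is a disjoint union of affine spaces, and its cohomology is the permutation module on the components. The components meeting $M$ give a summand isomorphic to the group algebra of $M$, stable under $(M\times M)\rtimes H$. So $V'$ is an $H$-summand of $V_\chi$, and we have a contradiction.

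In the other case, let $E$ be an $\cO[M\rtimes H]$-lattice in $V'$. Let $z$ act on $Y$ by acting on the values of functions. This commutes with $(M\times M)\rtimes H$, and the set of fixed points is $Y\cap\underline{\bM}=M$. For a locally closed subvariety $Y'$ which is stable under $z$, $H$ and the right action of $M$, put
$$C(Y')=R\Gamma_c(Y',\cO)\otimes^L_{\cO M}E.$$
This is a complex of $\cO[\gen{z}\times H]$-modules. By (D4), $C(Y)\cong V[-d]$, where $V$ is an $H$-stable lattice in $V_\chi$.

Let $Y_0$ be the closed set of $u\in Y$ with $z(u)\in uM$. The group $\gen{z}\times M$ acts freely on $Y\setminus Y_0$, so $C(Y\setminus Y_0)$ is perfect over $\cO\gen{z}$ and has no Tate cohomology. The map $u\mapsto u^{-1}z(u)$ is locally constant on $Y_0$, so the fixed point set $M$ is open and closed in $Y_0$. Hence $C(M)=E$ is a summand of $C(Y_0)$, with $z$ acting trivially. We conclude that $\hat H^0(\gen{z},E)=E/vE$ is a direct summand of
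$$\hat H^0(\gen{z},C(Y_0))\cong\hat H^0(\gen{z},C(Y))\cong\hat H^{-d}(\gen{z},V).$$
In particular, $E/vE$ is a subquotient of $V$ as an $\cO H$-module.

Let $\zeta$ be the $v'$-part of the eigenvalue found in Step 3, and let $E_\zeta$ and $V_\zeta$ be the $\zeta$-eigenspaces of $y_{v'}$. Then $E_\zeta/vE_\zeta$ is a nonzero subquotient of $V_\zeta$, so $V_\zeta\neq0$. If $v$ divides $n$, then $y_v^{n_v/v}$ acts nontrivially on $E_\zeta$. As $v$ is odd, Minkowski's lemma shows that it acts nontrivially on $E_\zeta/vE_\zeta$, and hence on $V_\zeta$. In any case $y$ has an eigenvalue on $V_\chi$ of order divisible by $n$, which is a contradiction.
\end{proof}

\section{Quasisimple groups}\label{Simple}

Together with Theorem \ref{notinert}, the following result proves Theorem \ref{main}.

\begin{thm}\label{allinert}
Every quasisimple factor $(X,\theta)$ of $\chi$ is inert.
\end{thm}

Suppose that $\sigma$ fixes $\theta$. Let $\theta'$ extend $\theta$ to a finite group $J\vartriangleright X$, and write $\theta'^\sigma=\theta'\nu$ with $\nu\in\Irr(J/X)$. Changing the extension changes $\nu$ only by a character of $p$-power order. So for $j\in J$, the $p'$-part of $\nu(j)$ depends only on the outer automorphism induced by $j$. Since $\theta$ extends to $X\rtimes\hat A$ for a finite central extension $\hat A$ of $\Aut(X)_\theta$, this defines a linear character $\omega_\theta$ of $\Out(X)_\theta$. It has $\ell$-power order, as $\sigma$ does. Thus $\theta$ is inert if and only if $\theta^\sigma=\theta$ and $\omega_\theta=1$.

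We first isolate the arithmetic that lets us use Theorem \ref{descent}.

\begin{lem}\label{zsigmondy}
Let $p$ and $p_1$ be odd primes dividing $q_0^{d_0}+1$ and $q_0^{d_1}+1$ respectively. Suppose $d=\mathrm{lcm}(d_0,d_1)$ is an odd multiple of both $d_0$ and $d_1$. Then $p_1$ divides $q_0^{d_0}+1$, or $p$ divides $q_0^{d_1}+1$, or $q_0^d+1$ has an odd prime divisor other than $p$ and $p_1$.
\end{lem}

\begin{proof}
If $d=d_0$ or $d=d_1$, one of the first two statements holds. Otherwise $d\geq15$, and Zsigmondy's theorem gives a prime modulo which $q_0$ has order $2d$. It is neither $p$ nor $p_1$.
\end{proof}

\begin{lem}\label{signed}
In the situation of Section \ref{Descent}, suppose that for each $\pi$ the space $V_\pi$ contains vectors $e_a$, indexed by the eigenvalues $a\neq1$ of $t$, subject only to the relations $e_{a^{-1}}=-e_a$, and such that $w(e_a)=e_{a^{q_0}}$. Then no eigenvalue of $s^m$ has order divisible both by $p$ and by another odd prime $p_1$.
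\end{lem}

\begin{proof}
By Theorem \ref{descent}, $w$ has no fixed vector. So for each $a$ there is a least $d(a)>0$ such that $w^{d(a)}(e_a)=-e_a$. Then $q_0^{d(a)}+1$ is divisible by the order of $a$, and it divides $N_\pi$.

Suppose there is an eigenvalue of the kind described, and let $a$ be its $\{p,p_1\}$-part. Then $d(a)$ is the least common multiple of $d(a_p)$ and $d(a_{p_1})$, and is an odd multiple of each. The three alternatives of Lemma \ref{zsigmondy} contradict Theorem \ref{descent} for $\pi=\{p\}$, $\{p_1\}$ and $\{p,p_1\}$ respectively.
\end{proof}

\begin{lem}\label{typeA}
Theorem \ref{allinert} holds if $X=\bG^F$ has type $A$ and $p\neq r$.
\end{lem}

\begin{proof}
We use the notation of Section \ref{Descent}, and first show that $\tilde\theta$ may be chosen $\sigma$-fixed.

The irreducible characters of $\tilde X$ are parametrized by partition-valued functions on the roots of unity of order prime to $r$. The support of the function is the set of eigenvalues of $s$. The group $\Lin$ acts by translations, and Galois automorphisms act through the roots of unity. The function of $\tilde\theta$ has the form $a\mapsto f(a^m)$. The support $\Omega$ of $f$ is the set of eigenvalues of $s^m$. The translations of $f$ induced by $\Lin$ form a cyclic group $T$ of roots of unity, and no nontrivial element of $T$ preserves $f$.

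Let $\cS$ be the group of maps $a\mapsto a^j\nu$ which preserve $f$, where $j\in\hat\Z^\times$ and $\nu\in T$. Such a map is determined by its exponent $j$, so $\cS$ is abelian. Each Galois automorphism fixing $\theta$ gives an element of $\cS$. So does each $\phi\in\cN$, with exponent $\pm r^{\deg\phi}$, the sign being negative when $\phi$ involves the graph automorphism.

Let $\Omega_\pi$ be the set of $\pi$-parts of elements of $\Omega$. The determinants $e_a$ on the blocks of $\tilde\bL$, for $a\in\Omega_\pi$, are a basis of its rational character group. That of $\bL$ is the quotient by $\sum e_a$. Since $\lambda$ corresponds to $\sum a\otimes e_a$, an element of $\cN$ acts as its exponent times the permutation of $\Omega_\pi$ given by its element of $\cS$.

Let $g\in\cS$ come from $\sigma\tau$, as in (L3). It has odd order, so it fixes $2$-parts. As $k-1$ is a unit, $g$ has a unique fixed point among the $p$-power roots of unity, and this lies in $T$. After multiplying $\tilde\theta$ by an element of $\Lin$, we may assume the fixed point is $1$. Then $\cS$ acts on $p$-parts by power maps, and $g$ acts on them as $\sigma$. In particular, $f$ is $\sigma$-invariant provided that
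\begin{equation}\label{claim}
g\text{ fixes }a_{p'}\text{ for every }a\in\Omega\text{ with }a_p\neq1.
\end{equation}
By (L1), $\Omega_p$ is closed under inversion. There are three cases.

Suppose first that $\cN_0$ contains an element of exponent $-1$. It has a unique fixed point among the roots of unity of odd order, which we may again move to $1$. Then $\cS$ acts on odd parts by power maps. Choose $F_0$ with exponent $q_0$. The vectors $e_a-e_{a^{-1}}$ satisfy the hypothesis of Lemma \ref{signed}, and \eqref{claim} follows. In the other two cases, $\cN_0$ acts trivially on the character group of $\tilde\bL$.

Suppose next that $F_0$ has exponent $q_0$ and that $\Omega_p\neq\{1\}$. Since $w$ has no fixed vector in $V_{\{p\}}$, the set $\Omega_p$ is a single $F_0$-orbit. It does not contain $1$, so inversion and $\sigma$ generate a group acting freely on it. Hence $d=\abs{\Omega_p}$ is divisible by $2\ell$. Now $N_{\{p\}}=(q_0^d-1)/(q_0-1)$ is divisible by the cyclotomic values $\Phi_\ell(q_0)$ and $\Phi_{2\ell}(q_0)$. These are coprime odd numbers greater than $1$, contrary to Theorem \ref{descent}. So $\Omega_p=\{1\}$ and \eqref{claim} is vacuous.

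Suppose finally that $F_0$ has exponent $-q_0$. An orbit of even length on $\Omega_\pi$ would give a fixed vector of $w$. So all orbits have odd length, and
$$N_\pi=(q_0+1)^{-1}\prod(q_0^d+1),$$
where $d$ runs over the orbit lengths.

If $p$ divides $q_0+1$, let $\pi$ be the set of odd primes other than $p$. As $p\nmid N_\pi$, the set $\Omega_\pi$ is a single orbit. So $g$ acts on it as some $\ell$-element $h$ of the cyclic group of permutations of $\Omega$ generated by $F_0$. This $h$ fixes $2$-parts. It also fixes $p$-parts, since $-q_0\equiv1\bmod p$. So $gh^{-1}$ acts on $\Omega$ as $\sigma$, and $f$ is $\sigma$-invariant.

If $p\nmid q_0+1$, suppose \eqref{claim} fails for $a$. Then $g$ moves $a_{p_1}$ for some odd prime $p_1\neq p$. Let $d_0$ and $d_1$ be the orbit lengths of $a_p$ and $a_{p_1}$. Then $p$ divides $q_0^{d_0}+1$. As $F_0^{d_1}$ fixes both $a_{p_1}$ and $g(a_{p_1})$, its exponent fixes their ratio, so $p_1$ divides $q_0^{d_1}+1$. An orbit of odd length does not contain both $a_p$ and $a_p^{-1}$, so $\Omega_p$ and $\Omega_{\{p,p_1\}}$ each have at least two orbits. With $d=\mathrm{lcm}(d_0,d_1)$, we deduce that $q_0^{d_0}+1$ divides $N_{\{p\}}$, that $q_0^d+1$ divides $N_{\{p,p_1\}}$, and that $(q_0^{d_1}+1)/(q_0+1)$ divides $N_{\{p_1\}}$. So Lemma \ref{zsigmondy} contradicts Theorem \ref{descent}.

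We may now assume that $\sigma$ fixes $\tilde\theta$. Let $D$ be the group of field and graph automorphisms. By the results of Kawanaka and of Cabanes and Sp\"ath in \cite[Section 4]{CS}, there is a $D$-invariant character $\Gamma$ of $X$, induced from an $r$-subgroup, with $[\Gamma,\tilde\theta_X]=1$. Inertness is invariant under automorphisms, so we may assume $[\Gamma,\theta]=1$. As $\sigma$ fixes $\Gamma$ and $\tilde\theta_X$, it fixes $\theta$. In the same way, an element of $D$ fixing $\tilde\theta_X$ fixes $\theta$. So $\Aut(X)_\theta$ is generated by the images of $\tilde X_\theta$ and $D_\theta$.

The Clifford correspondent of $\tilde\theta$ is a $\sigma$-fixed extension of $\theta$ to $\tilde X_\theta$, so $\omega_\theta$ is trivial on $\tilde X_\theta$. Let $\phi\in D_\theta$ be an $\ell$-element, let $\theta'$ extend $\theta$ to $J=X\rtimes\gen{\phi}$, and write $\theta'^\sigma=\theta'\nu$. The character $\Gamma$ is projective at $p$ and $\phi$-invariant, and $J/X$ is a cyclic $p'$-group. So $\Gamma$ is the restriction of a projective character $\Gamma'$ of $J$, and
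$$1=[\Gamma,\theta]=\sum_{\beta\in\Irr(J/X)}[\Gamma',\theta'\beta].$$
The characters $\theta'\beta$ and $\theta'\beta\nu=(\theta'\beta)^\sigma$ agree on $p$-regular elements. Hence the sum is divisible by the order of $\nu$. So $\nu=1$, and $\omega_\theta=1$.
\end{proof}

\begin{lem}\label{othertypes}
Theorem \ref{allinert} holds if $X=\bG^F$ is not of type $A$ and $p\neq r$.
\end{lem}

\begin{proof}
Let $\theta\in\mathcal{E}(X,s)$ and write $s=s_2s_ps_1$, where $s_1$ has order prime to $2p$. By Theorem \ref{easycases} we may assume $s_p\neq1$. Let $\bL^*$ be the Levi subgroup $C_{\bG^*}(s_p)$.

The class of $s_p$ is determined by $\theta$, so (L2) shows that $s_p$ is conjugate to all generators of $\gen{s_p}$. Hence some $p'$-element of the Weyl group acts on the $p$-torsion of $Z(\bL^*)$ with an eigenvalue of order $p-1$. Its characteristic polynomial on $Z(\bL^*)$ is then divisible by $\Phi_{p-1}$, which has degree at least $6$. The Weyl group of $E_6$ has no element of order greater than $12$. So either $\bG$ has type $B$, $C$ or $D$ and rank at least $6$, or it has type $E_7$ or $E_8$ and $\bL^*$ has semisimple rank at most $2$.

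We define a connected normal subgroup $\bD$ of $\bL^*$ containing $s_1$. In types $B$, $C$ and $D$, let $\bD$ be the factor which acts on the fixed space of $s_p$ in the natural module. Here Lemma \ref{signed} applies, with $e_a$ the determinant on the block of the eigenvalue $a$. Indeed, an element of $\cN$ of degree $i$ acts on the characters of a maximal torus as $r^i$ times a signed permutation, up to conjugacy in $\bL$. It fixes $\lambda$, so the signed permutation takes $e_a$ to $e_{a^{r^i}}$. By the lemma, $s_1$ is trivial on the other eigenspaces of $s_p$, so $s_1\in\bD$.

In types $E_7$ and $E_8$, let $\bD=[\bL^*,\bL^*]$. By (L1), some element inverts $s_p$ and centralizes $s_1$. It is congruent modulo $\bL^*$ to the element $-1$ of the Weyl group, so it inverts $\bL^*/\bD$. As $s_1$ has odd order, again $s_1\in\bD$.

Take a regular embedding $\bG\subseteq\breve\bG$ and put $\breve X=\breve\bG^F$. Then $Z(X)$ and $\breve X/XZ(\breve X)$ are $2$-groups. Choose $\breve\theta\in\Irr(\breve X)$ over $\theta$, trivial on the odd part of $Z(\breve X)$. The possible choices differ by linear characters of $2$-power order, so $\sigma\tau$ fixes $\breve\theta$. From now on $s$, $\bL^*$ and $\bD$ denote the corresponding objects in the dual of $\breve\bG$. The odd part of $s$ lies in the derived group, and still $s_1\in\bD$.

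Let $\rho$ be the unipotent character of $C(s)^F$ corresponding to $\breve\theta$ under Lusztig's Jordan decomposition. All components of $C(s)$ are classical, without triality. Unipotent characters of such groups are determined by their multiplicities in the Deligne--Lusztig characters \cite[Section 4.4]{GM}, and so the same is true of $\breve\theta$. In particular, a Galois automorphism $\gamma$ takes the label $(s,\rho)$ to $(s^\gamma,\rho)$, where $s^\gamma$ is the corresponding power of $s$ (compare \cite{SV}).

So there is an $F$-fixed element $g$ of the dual group with $s^g=s^{\sigma\tau}$ and $\rho^g=\rho$. Replacing $g$ by its $\ell$-part, we may assume it is an $\ell$-element. It normalizes $\bL^*$ and $\bD$. Having odd order, it induces an inner automorphism of the algebraic group $\bD$. The cokernel of $\bL^{*F}\to(\bL^*_\ad)^F$ is a $2$-group. Hence some $\ell$-element $g_0\in\bL^{*F}$ acts on $\bD$ as $g$ does and centralizes the other components of $\bL^*$.

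Since $g$ centralizes $s_2$, the commutator $[g_0,s_2]$ is central in $\bL^*$, and it is trivial because the orders are coprime. So $s^{g_0}=s_2s_ps_1^\tau=s^\tau$. Also $g_0$ fixes $\rho$, since it acts as $g$ on the components of $C(s)$ in $\bD$ and trivially on the others. Therefore $\tau$ fixes $\breve\theta$. It permutes the constituents of $\breve\theta_X$, commuting with the transitive action of an abelian $2$-group, and it has odd order. So $\tau$ fixes $\theta$, and then so does $\sigma$.

It remains to show that $\omega_\theta=1$. Let $\iota$ be the pinned automorphism of $\breve\bG$ which acts on the root datum as minus the longest element of the Weyl group. It commutes with $F$ and takes each $R_\bT(\vartheta)$ to $R_\bT(\vartheta^{-1})$. So it takes $\breve\theta$ to its complex conjugate, and $\bar\theta$ is conjugate to $\theta$ under $\Aut(X)$. In the types at hand, the elements of odd order in $\Out(X)$ are central \cite[Section 2.5]{GLS}. Hence $\omega_\theta$ and $\omega_{\bar\theta}=\overline{\omega_\theta}$ agree on them. As $\omega_\theta$ has odd order, it is trivial.
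\end{proof}

\begin{proof}[Proof of Theorem \ref{allinert}]
If $p\nmid\abs{X}$ then $\theta$ is clearly inert, so suppose $p$ divides $\abs{X}$. If $X=\bG^F$, the result follows from Theorem \ref{easycases} and Lemmas \ref{typeA} and \ref{othertypes}.

Apart from ${}^2E_6(2)$, the groups of Lie type with exceptional multipliers have no prime divisor as large as $19$, and neither does the Tits group \cite[Section 6.1]{GLS}. So by the classification, the remaining possibilities for $X/Z(X)$ are an alternating group of degree at least $19$, a sporadic group, and ${}^2E_6(2)$.

In the last case, if $\theta$ is a character of the quotient $\bG^F$ of $X$, then the first part of the proof of Lemma \ref{othertypes} shows that $s_p=1$, and Theorem \ref{easycases} applies. If not, then $\Out(X)_\theta$ is a $2$-group, since $\Out(X)=S_3$ acts faithfully on the four-group in $Z(X)$. For the alternating and sporadic groups, $\Out(X)$ is itself a $2$-group. In all these cases it therefore suffices to show that $\sigma$ fixes $\theta$.

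For the double covers of the alternating groups this holds because, by Schur's work, $\Q(\theta)$ has degree at most $2$. In the other cases, suppose $\sigma$ moves $\theta$. By (L3), $\tau$ also moves $\theta$. So for some prime $p_1\neq p,\ell$, the image of $I_{p_1}$ in $\Gal(\Q(\theta)/\Q)$ has order divisible by $\ell$, and in particular $p_1\geq7$. By Theorem \ref{congruence} with $\psi=1$, the group $X$ has an element of order $pp_1\geq133$. As $p$ and $p_1$ do not divide $\abs{Z(X)}$, so does $X/Z(X)$. But no element of a sporadic group or of ${}^2E_6(2)$ has order greater than $119$ \cite{Atlas}.
\end{proof}

This completes the proof of Theorem \ref{main}. The results of Section \ref{Arbitrary} do not depend on the classification, and it would be interesting to know whether linked primes can also be treated without it.

\end{document}
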